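# Von Neumann equivalence of graph products and quantum isomorphism of graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ishan and Wu proved that von Neumann orbit equivalence is preserved by graph products over a fixed graph. We show that the graph may also be changed by a quantum isomorphism in the sense of Bichon. For atomic graphs and arbitrary countably infinite vertex groups we prove the converse, which classifies these graph products up to von Neumann equivalence. In particular, von Neumann equivalence of right-angled Artin groups is algorithmically undecidable.

## 1. Introduction

A *von Neumann coupling* of countable groups $\Gamma,\Lambda$ is a nonzero semifinite von Neumann algebra $(M,\mathrm{Tr})$ with commuting trace-preserving actions $\sigma$ of $\Gamma$ and $\alpha$ of $\Lambda$, each having a fundamental domain of finite trace. A *fundamental domain* is a projection whose translates sum to $1$. The groups are *von Neumann equivalent* (vNE) if a coupling exists [IPR]. They are *von Neumann orbit equivalent* (vNOE) if some coupling has a common fundamental domain [IW].

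Tracial von Neumann algebras $A,B$ are vNOE if there are a tracial von Neumann algebra $Q$ and a normal unital $*$-homomorphism $\phi:B\to A\bar\otimes Q$ with
$$(\tau_A\otimes\mathrm{id})\phi(b)=\tau_B(b)1,\qquad \overline{\mathrm{span}}\ \phi(B)(1\otimes Q)=L^2(A\bar\otimes Q).\tag{1}$$
Two groups are vNOE if and only if their group von Neumann algebras are [IW].

Graphs are simple. We write $\sim$ for adjacency, $\mathrm{lk}\,v$ for the set of neighbours of $v$, and $\mathrm{st}\,v=\{v\}\cup\mathrm{lk}\,v$. Following [BKS], a finite graph is *atomic* if it is connected, has girth at least $5$ and minimal degree at least $2$, and the complement of every star is connected.

### Previous results

* **Ishan–Wu [IW].** Two graph products over the *same* countable graph are vNOE if corresponding vertex groups, or vertex algebras, are vNOE.
* **Horbez–Huang [HH], Escalier–Horbez [EH].** For a class of graphs containing the atomic ones, graph products of infinite groups are measure equivalent if and only if a graph isomorphism matches the vertex groups up to orbit equivalence.
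* **Horbez–Ioana [HI].** For a class of graphs containing the atomic ones, isomorphic graph products of diffuse tracial algebras have isomorphic graphs.
* **Drimbe–Vaes [DV].** If graph products of nonamenable stably solid II$_1$ factors over rigid graphs are vNE, then each link algebra of one is vNE to a link algebra of the other. The rigid graphs need not be isomorphic.

The last result is the strongest rigidity theorem for vNE of graph products that I know of. It gives a necessary condition only, and excludes amenable vertex algebras.

### New results

The following is the two-graph version of Bichon's quantum automorphism group [Bi].

**Definition.** Let $\mathcal G,\mathcal H$ be countable graphs with vertex sets $V,W$. A *Bichon isomorphism* from $\mathcal G$ to $\mathcal H$ over a nonzero von Neumann algebra $Q$ is a family of projections $u_{vw}\in Q$ such that:

* **(Q1)** $\sum_w u_{vw}=1$ for each $v$, and $\sum_v u_{vw}=1$ for each $w$.
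* **(Q2)** $u_{vw}u_{v'w'}=0$ if exactly one of $v\sim v'$, $w\sim w'$ holds.
* **(Q3)** $u_{vw}$ and $u_{v'w'}$ commute if $v\sim v'$ and $w\sim w'$.

Over $\mathbb C$ this is an ordinary graph isomorphism. We will often use the following observation.

**(Q4)** If $u_{vw}u_{v'w'}\ne0$, then $v,v'$ are equal (respectively are adjacent, have a common neighbour) if and only if the same holds for $w,w'$.

For a common neighbour $c$ of $v,v'$, this follows by inserting $1=\sum_d u_{cd}$ between the two factors. The converse is symmetric.

**Theorem A.** *Let $u$ be a Bichon isomorphism between countable graphs $\mathcal G,\mathcal H$ over a tracial von Neumann algebra. Let $(A_v)_{v\in V}$ and $(B_w)_{w\in W}$ be tracial von Neumann algebras such that $A_v$ and $B_w$ are vNOE whenever $u_{vw}\neq0$. Then their graph products over $\mathcal G$ and $\mathcal H$ are vNOE. The same holds for countable groups.*

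The theorem of Ishan and Wu is the case $u_{vw}=\delta_{vw}$. On atomic graphs our hypothesis is also necessary, even for the weaker conclusion vNE.

**Theorem B.** *Let $\Gamma,\Lambda$ be graph products of countably infinite groups $(\Gamma_v)$, $(\Lambda_w)$ over atomic graphs $\mathcal G,\mathcal H$. The following are equivalent.*

1. *$\Gamma$ and $\Lambda$ are vNE.*
2. *$\Gamma$ and $\Lambda$ are vNOE.*
3. *There is a Bichon isomorphism $u$ from $\mathcal G$ to $\mathcal H$ over a tracial von Neumann algebra such that $\Gamma_v$ and $\Lambda_w$ are vNOE whenever $u_{vw}\ne0$.*

*Moreover, every coupling $M$ of $\Gamma$ and $\Lambda$ has a common fundamental domain $p$ and such a $u$ over $pMp$, with $p$ and all $u_{vw}$ commuting with $M^{\Gamma\times\Lambda}$.*

Let $A_{\mathcal G}$ be the right-angled Artin group of $\mathcal G$. Two II$_1$ factors are *virtually isomorphic* if they have a nonzero bimodule of finite dimension on both sides.

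**Theorem C.** *For atomic graphs $\mathcal G,\mathcal H$, the factors $L(A_{\mathcal G})$ and $L(A_{\mathcal H})$ are virtually isomorphic if and only if the graphs are Bichon isomorphic over a matrix algebra. Furthermore:*

1. *There are atomic graphs for which $A_{\mathcal G},A_{\mathcal H}$ are vNOE and have virtually isomorphic factors, but are not measure equivalent and have non-isomorphic factors.*
2. *There are atomic graphs for which $A_{\mathcal G},A_{\mathcal H}$ are vNOE, but are not measure equivalent and do not have virtually isomorphic factors.*
3. *No algorithm decides, given two atomic graphs, whether their right-angled Artin groups are vNE. The same holds for vNOE.*

By contrast, measure equivalence and isomorphism of the factors both reduce to graph isomorphism for these groups [HH, HI].

**Corollary D.** *Let $\Gamma$ be as in Theorem B. In every self-coupling of $\Gamma$, the two fundamental domains have equal trace. The groups $\Gamma$ and $\Gamma\times\mathbb Z/2$ are vNE but not vNOE. Consequently vNE is not preserved by graph products, even for infinite vertex groups.*

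The route through extension graphs follows [BKS, HH, EH]. Lemma 4.2 adapts Popa's spectral gap and malleability arguments [P1, P2]; compare [IPP, CH]. The main additional difficulty is that the projections describing a coupling do not commute, so we must prove that enough of them do. Theorem B is proved for atomic graphs only, a smaller class than that of [EH].

## 2. Proof of Theorem A

A word $v_1\cdots v_n$ is *reduced* if there are no $i<j$ with $v_i=v_j$ and $v_k\sim v_i$ for all $i<k<j$. The graph product $A$ is the unique tracial von Neumann algebra generated by trace-preserving copies of the $A_v$ in which adjacent algebras commute, and products of trace-zero elements along nonempty reduced words have trace zero. These products and $1$ span a weakly dense $*$-subalgebra. The construction is compatible with graph products of groups [CF], so it suffices to treat algebras.

Let $u$ have entries in $Q_1$. For $u_{vw}\neq0$ choose $\phi_{vw}:B_w\to A_v\bar\otimes Q_{vw}$ satisfying (1). Put $Q_0=\bar\bigotimes_{v,w}Q_{vw}$ and $Q=Q_0\bar\otimes Q_1$. By (Q1),
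$$\phi_w(b)=\sum_v\phi_{vw}(b)\otimes u_{vw}$$
defines a normal unital $*$-homomorphism $B_w\to A\bar\otimes Q$.

**Commutation.** If $w\sim w'$, only pairs $v\sim v'$ contribute to $\phi_w(b)\phi_{w'}(b')$. For such pairs $\phi_{vw}(b)$ commutes with $\phi_{v'w'}(b')$, and $u_{vw}$ commutes with $u_{v'w'}$. So $\phi_w$ and $\phi_{w'}$ have commuting ranges.

**Independence.** Suppose $w_1\cdots w_n$ is reduced and $u_{v_1w_1}\cdots u_{v_nw_n}\ne0$. We claim that $v_1\cdots v_n$ is reduced.

Otherwise $v_i=v_j$ for some $i<j$, with $v_k\sim v_i$ for $i<k<j$. By (Q2) and (Q3), $u_{v_iw_i}$ commutes with all the intermediate factors. Hence $u_{v_iw_i}u_{v_kw_k}\neq0$ for $i<k\le j$. By (Q4), $w_j=w_i$ and $w_k\sim w_i$ for $i<k<j$, a contradiction.

If $b_i\in B_{w_i}$ has trace zero, then $\phi_{v_iw_i}(b_i)$ lies in the ultraweakly closed span of the tensors $a\otimes q$ with $a\in A_{v_i}$ of trace zero. The claim and separate continuity of multiplication give
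$$(\tau_A\otimes\mathrm{id})\big(\phi_{w_1}(b_1)\cdots\phi_{w_n}(b_n)\big)=0.$$
Thus the $\phi_w$ extend to a trace-preserving embedding $\phi$ of the graph product $B$, satisfying the first condition in (1).

**Density.** Let $\mathcal V=\overline{\mathrm{span}}\,\phi(B)Q$. It is invariant under left multiplication by $\phi(B)$ and right multiplication by $Q$. For $q\in Q_{vw}$,
$$\phi_w(b)(q\otimes u_{vw})=\phi_{vw}(b)q\otimes u_{vw}.$$
So $a\otimes1\otimes u_{vw}\in\mathcal V$ for all $a\in A_v$. Summing over $w$ gives $A_v\subset\mathcal V$.

As in [IW], $\phi(b)qa=\phi(b)aq\in\mathcal V$ for $q\in Q$ and $a\in A_v$, so $\mathcal VA_v\subset\mathcal V$. Therefore $\mathcal V$ contains all products of vertex elements and elements of $Q$. Hence $\mathcal V=L^2(A\bar\otimes Q)$. ∎

## 3. Combinatorics of atomic graph products

In Sections 3–5, $\Gamma$ and $\Lambda$ are as in Theorem B. Every statement about one applies to the other.

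### Parabolic subgroups

For $S\subset V$ let $\Gamma_S=\langle\Gamma_v:v\in S\rangle$ and $S^\perp=\bigcap_{v\in S}\mathrm{lk}\,v$. A conjugate of $\Gamma_S$ is *parabolic of type $S$*. The retractions $\Gamma\to\Gamma_v$ show that the type is well defined. We use two facts from [AM, Section 3]:

* **(P1)** $g\Gamma_Sg^{-1}\cap\Gamma_T=h\Gamma_Rh^{-1}$ for some $R\subset S\cap T$ and $h\in\Gamma_T$.
* **(P2)** $N_\Gamma(\Gamma_S)=\Gamma_{S\cup S^\perp}$ for $S\ne\emptyset$.

By (P1), a proper inclusion of parabolic subgroups gives a proper inclusion of types. It has infinite index because the vertex groups are infinite.

In a graph without triangles or squares,
$$\text{two distinct neighbours of }v\text{ lie in }\mathrm{st}\,v'\text{ only if }v'=v.\tag{2}$$
Also, an atomic graph has no cut vertex. Indeed, by (2), every component of $\mathcal G\setminus\{v\}$ meets the connected set $\mathcal G\setminus\mathrm{st}\,v$.

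### The extension graph

The *extension graph* $X$ of $\Gamma$ [KK] has as vertices the cosets $gv:=g\Gamma_{\mathrm{st}\,v}$, labelled by their type $v$. Its edges are $gv\sim gv'$ for $v\sim v'$. The type map is a graph homomorphism $X\to\mathcal G$. So $X$ has no triangles, and each *chamber* $gV$ is an induced copy of $\mathcal G$. We identify $V$ with the chamber of $1$. Let $Y\supset W$ be the extension graph of $\Lambda$.

For $x=gv$ put
$$\Gamma_x=g\Gamma_vg^{-1},\qquad \hat\Gamma_x=N_\Gamma(\Gamma_x)=g\Gamma_{\mathrm{st}\,v}g^{-1}.$$
The subgroup $\Gamma_x$ determines $x$. An *edge group* is a subgroup $\Gamma_x\Gamma_{x'}$ with $x\sim x'$. It is self-normalizing by (P2). By (P1), its nontrivial parabolic subgroups are $\Gamma_x$, $\Gamma_{x'}$ and itself.

**Lemma 3.1.** *If $x\neq x'$, then $\hat\Gamma_x\cap\hat\Gamma_{x'}$ lies in an edge group, and so has infinite index in $\hat\Gamma_x$. Also, $x$ and $x'$ have at most one common neighbour.*

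*Proof.* By (P1), the intersection equals $g\Gamma_Rg^{-1}=g'\Gamma_Rg'^{-1}$ with $x=gv$, $x'=g'v'$ and $R\subset\mathrm{st}\,v\cap\mathrm{st}\,v'$. Suppose $R$ contains two neighbours of $v$. Then (2) gives $v'=v$ and $R^\perp\subset\{v\}$. By (P2), $g^{-1}g'\in\Gamma_{\mathrm{st}\,v}$, so $x=x'$. Hence $R$ is contained in an edge.

If $c\ne c'$ were common neighbours, then $\Gamma_c,\Gamma_{c'}$ would lie in this edge group. So $c\sim c'$, giving a triangle. ∎

In particular, (2) holds in $X$.

### Walls

Let $\mathcal T_v$ be the Bass–Serre tree of
$$\Gamma=\Gamma_{\mathrm{st}\,v}*_{\Gamma_{\mathrm{lk}\,v}}\Gamma_{V\setminus\{v\}}.$$
A vertex $x\in X$ of type $v$ is also a vertex of $\mathcal T_v$. The edges of $\mathcal T_v$ at $x$ are the labelled cosets $[g,v]:=g\Gamma_{\mathrm{lk}\,v}$ with $gv=x$. We call them the *walls at $x$*. The group $\Gamma_x$ permutes them simply transitively.

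For $v\sim v'$ we have $\Gamma_{\mathrm{lk}\,v}\cap\Gamma_{\mathrm{lk}\,v'}=1$. For $a\in\Gamma_v$ and $a'\in\Gamma_{v'}$ we have $[ga,v]=[gaa',v]$ and $[ga',v']=[gaa',v']$. This proves:

**(W)** A pair of walls at adjacent vertices equals $([g,v],[g,v'])$ for a unique $g\in\Gamma$ and a unique ordered pair $v\sim v'$.

For $x$ of type $v$ and $g\in\Gamma$, let $\pi_x(g)$ be the first edge of the geodesic in $\mathcal T_v$ from $x$ to $g\Gamma_{V\setminus\{v\}}$. If $gv=x$, then $\pi_x(g)=[g,v]$.

Say that a step $g\to gs$, with $1\neq s\in\Gamma_t$, *crosses* the vertex $gt$. Such a step changes $\pi_x$ exactly when it crosses $x$. Two elements with the same value of $\pi_x$ are joined by steps not crossing $x$, obtained by following the geodesic between their vertices in $\mathcal T_v$.

If $x'\notin\mathrm{st}\,x$, the chambers containing $x'$ are joined by steps crossing vertices of $\mathrm{st}\,x'$. So they all have the same value of $\pi_x$, which we call $\pi_x(x')$.

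**Lemma 3.2.** *The map $\pi_x$ induces a bijection from the connected components of $X\setminus\mathrm{st}\,x$ to the walls at $x$.*

*Proof.* Adjacent vertices share a chamber, so $\pi_x$ is constant on components.

Each set $gV\setminus\mathrm{st}\,x$ is nonempty and connected. If $x\in gV$, this follows from atomicity. Otherwise, let $v$ be the type of $x$. Every vertex of $gV\cap\mathrm{st}\,x$ is a common neighbour of $x$ and $gv$. There is at most one such vertex, and $\mathcal G$ has no cut vertex.

It follows that $\pi_x$ is onto. If a step $g\to gs$ crosses $gt\ne x$, the two chambers share $g(\mathrm{st}\,t)$, which is not contained in $\mathrm{st}\,x$ by (2). Hence the fibres of $\pi_x$ are connected. ∎

We now identify each wall at $x$ with the corresponding component. Thus $gv'\in[g,v]$ whenever $v'\notin\mathrm{st}\,v$.

**Lemma 3.3.** *Let $D$ be a wall at $y\in Y$, and let $y_1\notin D\cup\{y\}$. Some $y'\in D$ has a common neighbour with $y$ but none with $y_1$.*

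*Proof.* Write $D=[h,w]$. If $y_1\sim y$, then by (W) we can choose $h$ with $y_1=hw_1$. Take $y'=hw_1'$ with $w_1'\in\mathrm{lk}\,w_1\setminus\{w\}$. It is adjacent to $y_1$, and $Y$ has no triangles, so it works.

Suppose $y_1\notin\mathrm{st}\,y$. Choose distinct $w_1,w_2\in\mathrm{lk}\,w$ and $w_i'\in\mathrm{lk}\,w_i\setminus\{w\}$. A common neighbour of $hw_i'\in D$ and $y_1\notin D$ must lie in $\mathrm{lk}\,y$. By Lemma 3.1 it equals $hw_i$. This cannot happen for both $i$, since $y$ and $y_1$ have at most one common neighbour. ∎

**Lemma 3.4.** *Let $w',w''\in\mathrm{lk}\,w$, and let $h'\ne h''$ satisfy $h'^{-1}h''\in\Lambda_{\mathrm{lk}\,w}$. Put $y'=h'w'$ and $y''=h''w''$. If $y''\in[h',w']$ and $y'\in[h'',w'']$, then $y',y''$ lie in different walls at some $c\in Y$.*

*Proof.* The group $\Lambda_{\mathrm{lk}\,w}$ is the free product of its vertex groups. Write $h'^{-1}h''=s_1\cdots s_n$ in reduced form, with $s_i\in\Lambda_{t_i}$, and put $c=h't_1$.

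The resulting path from $h'$ to $h''$ crosses $c$ exactly once. Indeed, another crossing at step $j$ would require $t_j=t_1$, hence $j\ge3$, and
$$s_2\cdots s_{j-1}\in\Lambda_{\mathrm{st}\,t_1}\cap\Lambda_{\mathrm{lk}\,w}=\Lambda_{t_1},$$
which is impossible. So $\pi_c(h')\ne\pi_c(h'')$.

The hypotheses say that $\pi_{y'}(h')=\pi_{y'}(h'')$ and $\pi_{y''}(h')=\pi_{y''}(h'')$. Hence $c\neq y',y''$. All three vertices are adjacent to $h'w$, so $y',y''\notin\mathrm{st}\,c$. They lie in the walls $\pi_c(h')$ and $\pi_c(h'')$ respectively. ∎

## 4. Intertwining projections

Fix a coupling $(M,\mathrm{Tr})$ with fundamental domains $p_\Gamma,p_\Lambda$. Every subgroup $K\le\Lambda$ has a fundamental domain, namely a sum of translates of $p_\Lambda$. If $f,f'$ are any two fundamental domains for $K$ and $a\in M^K$, then
$$\|af\|_2^2=\sum_{k\in K}\|\alpha_k(f')af\|_2^2=\sum_{k\in K}\|f'a\,\alpha_{k^{-1}}(f)\|_2^2=\|a^*f'\|_2^2.$$
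So $\mathrm{Tr}_K(a)=\mathrm{Tr}(faf)$ is a faithful normal trace on $M^K_+$, independent of $f$. In particular it is $\Gamma$-invariant, and all $\Lambda$-fundamental domains have the same finite trace $\mathrm{Tr}_\Lambda(1)$.

For $K\le L\le\Lambda$ and $a\in M^K_+$, put
$$T_K^L(a)=\sum_{l\in L/K}\alpha_l(a),$$
an element of the extended positive cone of $M^L$. Building a $K$-fundamental domain from an $L$-fundamental domain shows that $\mathrm{Tr}_L\circ T_K^L=\mathrm{Tr}_K$.

For $H\le\Gamma$ and $K\le\Lambda$ define
$$z(H,K)=\bigvee\{e\in M^{H\times K}: e\text{ is a projection and }\mathrm{Tr}_K(e)<\infty\}.$$
This supremum is directed, and it is central in $M^{H\times K}$. Every $a\in M^{H\times K}$ with $\mathrm{Tr}_K(a^*a)<\infty$ satisfies $a=az(H,K)$. Define $z'(K,H)$ in the same way, using $\mathrm{Tr}_H$. These projections express Popa's intertwining-by-bimodules in a coupling.

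**Lemma 4.1.** *The following statements hold, as do their versions with $\Gamma$ and $\Lambda$ exchanged.*

* *(a) $\sigma_g\alpha_k(z(H,K))=z(gHg^{-1},kKk^{-1})$ and $z(H,\Lambda)=1$. If $H$ is infinite, then $z(H,1)=0$.*
* *(b) $z(H,K)\le z(H',K')$ if $H'\le H$ and $K\le K'$.*
* *(c) $z(H,K_1)z(H,K_2)=z(H,K_1\cap K_2)$.*
* *(d) If $z(H,K)z'(K,H')\ne0$, then $[H:H\cap H']<\infty$.*

*Proof.* (a) The first two claims are immediate. For an $H$-invariant projection $e$, each term of $\mathrm{Tr}(e)=\sum_g\mathrm{Tr}(e\sigma_g(p_\Gamma))$ is repeated $|H|$ times. This gives the third.

For the remaining parts, call $b\in M^{H\times K}_+$ *$K$-bounded* if $T_K^\Lambda(b)$ is bounded. Every projection $e\in M^{H\times K}$ with $\mathrm{Tr}_K(e)<\infty$ is a strong limit of $K$-bounded contractions. Indeed, $T_K^\Lambda(e)$ is integrable, so the projections $c_n=1_{[0,n]}(T_K^\Lambda(e))\in M^{H\times\Lambda}$ increase to $1$, and $T_K^\Lambda(c_nec_n)\le n$.

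(b) Monotonicity in $H$ is clear. A $K$-bounded $b$ is dominated by $T_K^{K'}(b)\in M^{H\times K'}$, which has finite $\mathrm{Tr}_{K'}$. So $b$ is supported under $z(H,K')$. Now take limits.

(c) Put $K=K_1\cap K_2$. Let $e\in M^{H\times K_1}$ be a projection with finite $\mathrm{Tr}_{K_1}$, and let $b$ be $K_2$-bounded. Since $K_1/K$ injects into $\Lambda/K_2$,
$$\mathrm{Tr}_K(ebe)=\mathrm{Tr}_{K_1}\big(eT_K^{K_1}(b)e\big)\le\|T_{K_2}^\Lambda(b)\|\,\mathrm{Tr}_{K_1}(e)<\infty.$$
Thus $be=be\,z(H,K)$. Taking limits and using (b) gives (c).

(d) There are a projection $e\in M^{H\times K}$ with finite $\mathrm{Tr}_K$ and an element $b\in M^{H'\times K}_+$ such that $ebe\ne0$ and $\sum_{g\in\Gamma/H'}\sigma_g(b)\le n$ for some $n$. Then
$$[H:H\cap H']\,\mathrm{Tr}_K(ebe)=\sum_{g\in H/(H\cap H')}\mathrm{Tr}_K(e\sigma_g(b)e)\le n\,\mathrm{Tr}_K(e)<\infty.\qquad∎$$

By (c), the projections $z(H,K)$ commute for fixed $H$. With $P,P'$ ranging over parabolic subgroups of $\Lambda$, put
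$$s(H,P)=z(H,P)\prod_{P'\lneq P}(1-z(H,P')).$$
These projections are pairwise orthogonal by (c) and (P1). Induction on the size of the type gives
$$z(H,P)=\sum_{P'\le P}s(H,P'),\qquad\sum_Ps(H,P)=1.\tag{3}$$
The projection $s(H,P)$ is invariant under $N_\Gamma(H)\times N_\Lambda(P)$, and its translates by $\Lambda/N_\Lambda(P)$ are orthogonal. So it has finite $\mathrm{Tr}_{N_\Lambda(P)}$, and
$$s(H,P)\le z(N_\Gamma(H),N_\Lambda(P)).\tag{4}$$

**Lemma 4.2.** *Let $H,H'\le\Gamma$ commute, with $H'$ nonamenable. Let $e\in M^{HH'\times\Lambda}$ be a nonzero projection, and let $\emptyset\ne S\subset W$ satisfy $S^\perp=\emptyset$. Then $e\,z(H,K)\neq0$ for some $w\in S$ and some vertex stabilizer $K$ of $\mathcal T_w$.*

*Proof.* **Reduction.** We may replace $M$ by $M\rtimes(\Gamma\times\Lambda)$, with the inner actions. Indeed, the expectation $E$ onto $M$ is faithful, equivariant and preserves each $\mathrm{Tr}_K$. If $f$ is an $H\times K$-invariant projection of finite $\mathrm{Tr}_K$ in the crossed product, then $E(f)$ is supported under $z(H,K)$, and hence so is $f$. Thus the projections $z(H,K)$ do not change.

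Let $a_g$ and $v_k$ be the commuting unitary representations implementing the two actions. Normalize $\mathrm{Tr}(p_\Lambda)=1$. The matrix units $v_k^*p_\Lambda v_l$ identify $M$ with $B(\ell^2\Lambda)\bar\otimes Q$ for a tracial $Q$, and $v$ with the right regular representation. Thus
$$e,\ a_g\in N:=M^\Lambda=L\Lambda\bar\otimes Q.$$
Write $\lambda_k$ for the canonical unitaries of $L\Lambda$.

For a $\Lambda$-set $I$, let $\mathcal E_I=\ell^2I\otimes\ell^2\Lambda\otimes L^2Q$. It is an $N$-bimodule, with $Q$ acting on the last factor and
$$\lambda_k(\delta_i\otimes\delta_l\otimes q)\lambda_m=\delta_{ki}\otimes\delta_{klm}\otimes q.$$
The algebra $(M^K,\mathrm{Tr}_K)$ is the basic construction of $LK\bar\otimes Q\subset N$, with its canonical trace. Its Jones projection is the projection onto $\ell^2K$, tensored with $1$. Hence $L^2(M^K,\mathrm{Tr}_K)\cong\mathcal E_{\Lambda/K}$. This has two consequences.

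* **(i)** If $0\ne\eta=e\eta\in\mathcal E_I$ commutes with $a_g$ for all $g\in H$, then $e\,z(H,K)\ne0$ for some point stabilizer $K$ of $I$. To see this, take a nonzero component $\eta_0\in L^2(M^K)$ and a nonzero spectral projection of $\eta_0\eta_0^*$ away from $0$.
* **(ii)** If $I$ has finite stabilizers, the representation $\mathrm{Ad}\,a$ of $\Gamma$ on $\mathcal E_I$ is contained in a multiple of the regular representation. Indeed, $L^2(M^K)$ embeds equivariantly in $L^2(M)$ for finite $K$, and $L^2(M)=\bigoplus_g\sigma_g(p_\Gamma L^2(M))$.

**The deformation.** For $w\in S$, orient the edge set $E_w$ of $\mathcal T_w$ invariantly and fix a vertex $o_w$. Let $I_w$ be the group of finitely supported functions $E_w\to\mathbb Z$. Let $c_w(k)\in I_w$ be the signed indicator of the geodesic from $o_w$ to $ko_w$, and let $|k|_w$ be its length. Then
$$c_w(kl)=c_w(k)+kc_w(l),\qquad\partial c_w(k)=\delta_{ko_w}-\delta_{o_w}.$$
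Give $\Omega_w=[-\pi,\pi]^{E_w}$ the product of uniform probability measures, and put $\Omega=\prod_{w\in S}\Omega_w$. Consider
$$N\subset N_w=(L^\infty(\Omega_w)\rtimes\Lambda)\bar\otimes Q\subset\widetilde N=(L^\infty(\Omega)\rtimes\Lambda)\bar\otimes Q.$$
Define commuting trace-preserving flows on $\widetilde N$, fixing $L^\infty(\Omega)\bar\otimes Q$, by
$$\theta^w_t(\lambda_k)=\exp(it\langle c_w(k),\omega_w\rangle)\lambda_k.$$
Put $\Theta_t=\prod_w\theta_t^w$.

The characters $\chi_n=\exp(i\langle n,\omega\rangle)$ identify $L^2(\widetilde N)$ with $\mathcal E_I$, where $I=\prod_wI_w$. Let $\Pi_w$ be the projection onto the part where $n_w=0$, and let $\Pi=\prod_w(1-\Pi_w)$. These projections are $N$-bimodular.

**Spectral gap.** If $n_w\ne0$ for all $w$, then $n$ has finite stabilizer. Indeed, a finite-index subgroup of the stabilizer fixes an edge in every $\mathcal T_w$. By (P1), it lies in a parabolic subgroup whose type is contained in $S^\perp=\emptyset$.

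By (ii) and nonamenability, there are a finite set $F\subset H'$ and $C>0$ such that $\|\eta\|_2\le C\sum_{h\in F}\|[a_h,\eta]\|_2$ on the range of $\Pi$. For $g\in H$, the contraction $b_g=a_ge$ commutes with each $a_h$, so
$$\|\Pi\Theta_t(b_g)\|_2\le2C\sum_{h\in F}\|a_h-\Theta_t(a_h)\|_2.$$
Fix $t=2^{-m}$ so small that $\|\Pi\Theta_t(b_g)\|_2^2\le\tau(e)/2$ for all $g\in H$. Put $r=\sin(\pi t)/(\pi t)\in[0,1]$. For $b=\sum_k\lambda_k\otimes q_k\in N$,
$$\|\Pi_w\Theta_t(b)\|_2^2=\sum_kr^{2|k|_w}\|q_k\|_2^2\le\sum_kr^{|k|_w}\|q_k\|_2^2=\tau(b^*\theta_t^w(b)).$$
Since $1-\Pi\le\sum_w\Pi_w$, we obtain
$$\sum_{w\in S}\tau(b_g^*\theta^w_t(b_g))\ge\tau(e)/2\qquad(g\in H).$$

Take the element of least norm in the closed convex hull of the tuples $(b_g^*\theta_t^w(b_g))_w\in\bigoplus_wL^2(N_w)$. It is nonzero and its entries are contractions. By uniqueness, it is fixed by the isometries $(\zeta_w)\mapsto(a_g^*\zeta_w\theta_t^w(a_g))$, $g\in H$. So for some $w$, writing $\theta=\theta^w$, there is $\zeta\in N_w$ with
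$$0\ne\zeta=e\zeta\theta_t(e),\qquad a_g\zeta=\zeta\theta_t(a_g)\quad(g\in H).\tag{5}$$

**Doubling.** Suppose the conclusion fails for this $w$. A subgroup preserving a nonempty finite set of vertices of $\mathcal T_w$ fixes a vertex. By Lemma 4.1(b), $e\,z(H,K)=0$ for every such subgroup $K$.

The element $\zeta\zeta^*=e\zeta\zeta^*$ commutes with all $a_g$, $g\in H$. Applying (i) to $I_w\setminus\{0\}$ gives $\zeta\zeta^*\in N$.

Let $\beta$ be the automorphism of $N_w$ induced by $\omega\mapsto-\omega$. It fixes $N$ and satisfies $\beta\theta_t=\theta_{-t}\beta$. Then $\theta_t(\beta(\zeta)^*\zeta)$ satisfies (5) with $2t$ in place of $t$. It is nonzero because $\beta(\zeta)\beta(\zeta)^*\zeta=\zeta\zeta^*\zeta\neq0$. After $m$ repetitions we have (5) with $t=1$.

Give $L^2(N_w)$ the usual left $N$-action and the right action through $\theta_1$. The vectors $\chi_n\theta_1(\lambda_l)\otimes q$ identify this bimodule with $\mathcal E_{I_w}$ for the affine action $k\cdot n=kn-c_w(k)$, because
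$$\lambda_k\chi_n\theta_1(\lambda_l)=\chi_{kn-c_w(k)}\theta_1(\lambda_{kl}).$$
The stabilizer of $n$ preserves $\partial n-\delta_{o_w}$, a finitely supported function on vertices with sum $-1$. So it preserves a nonempty finite set of vertices. Applying (i) to $\zeta$ gives a contradiction. ∎

## 5. Proof of Theorem B

Theorem A gives $3\Rightarrow2$, and $2\Rightarrow1$ is trivial. We prove the last assertion of the theorem, which gives $1\Rightarrow3$. For $x\in X$ and $y\in Y$ put
$$U_{xy}=z(\hat\Gamma_x,\hat\Lambda_y).$$
Then $\sigma_g\alpha_k(U_{xy})=U_{gx,ky}$, and each $U_{xy}$ commutes with $M^{\Gamma\times\Lambda}$. We will construct $p$ and $u$ inside the von Neumann algebra generated by the $U_{xy}$.

### Step 1. The matrix $U$ satisfies (Q1)

Suppose $s(\Gamma_x,P)\neq0$, and let $S$ be the type of $P$. By Lemma 4.1(a), $S\ne\emptyset$. We claim that $S\cup S^\perp$ lies in a star.

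If $S^\perp\neq\emptyset$, then $S$ or $S^\perp$ is a singleton, since $\mathcal H$ has no squares. The claim follows.

If $S^\perp=\emptyset$, write $x=gv$ and apply Lemma 4.2 with
$$H=\Gamma_x,\qquad H'=g\Gamma_{\mathrm{lk}\,v}g^{-1},\qquad e=\sum_{P'\text{ of type }S}s(\Gamma_x,P').$$
Here $H'$ is a free product of at least two infinite groups, so it is nonamenable. By (3), some parabolic subgroup of type $S$ lies in a vertex stabilizer of $\mathcal T_w$, where $w\in S$. This stabilizer has type $\mathrm{st}\,w$ or $W\setminus\{w\}$. So $S\subset\mathrm{st}\,w$, proving the claim.

By (P2), (3), (4) and monotonicity, $\bigvee_yU_{xy}=1$. Symmetrically, the projections $U'_{xy}=z'(\hat\Lambda_y,\hat\Gamma_x)$ satisfy $\bigvee_xU'_{xy}=1$, and they commute for fixed $y$.

Lemmas 3.1 and 4.1(d) give $U_{xy}U'_{x'y}=0$ for $x'\ne x$. Hence $U_{xy}\le U'_{xy}$. By symmetry $U=U'$, and the rows and columns of $U$ are partitions of unity. In particular, the construction of $U$ is symmetric in $\Gamma$ and $\Lambda$.

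We also obtain
$$z(\hat\Gamma_x,P)=0\quad\text{for every parabolic }P\lneq\hat\Lambda_y.\tag{6}$$
Indeed, this projection lies under $U_{xy}=U'_{xy}$. It is orthogonal to $U'_{xy}$ by the symmetric version of Lemma 4.1(d).

### Step 2. The matrix $U$ is a Bichon isomorphism from $X$ to $Y$

Fix $x\sim x'$ and put $E=\Gamma_x\Gamma_{x'}$. Suppose $s=s(E,P)\ne0$. Both $U_{xy}$ and $U_{x'y}$ lie under $z(E,\hat\Lambda_y)$. So they are orthogonal to $s$ unless $P\le\hat\Lambda_y$.

There must therefore be such a $y$. If it were unique, then $s$ would lie under both of the orthogonal projections $U_{xy},U_{x'y}$. So there are two, and $P$ lies in an edge group by Lemma 3.1.

By (3) and monotonicity, the projections $z(\Gamma_x,P)$, over all edge groups $P$, have supremum $1$. Hence $s(\Gamma_x,P)$ vanishes unless $P$ is an edge group or some $\Lambda_y$. Edge groups are self-normalizing, so they are excluded by (4) and (6). Thus $\sum_ys(\Gamma_x,\Lambda_y)=1$. Since $s(\Gamma_x,\Lambda_y)\le U_{xy}$ by (4), we get
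$$U_{xy}=s(\Gamma_x,\Lambda_y).$$
The same holds for $x'$.

Return to $s=s(E,P)\neq0$. Now
$$s\le z(\Gamma_x,P)=\sum_{\Lambda_y\le P}U_{xy},$$
and likewise for $x'$. Column orthogonality forces $P=\Lambda_y\Lambda_{y'}$ with $y\sim y'$. Consequently $s=z(E,P)$, which is central in $M^{E\times P}$.

This algebra contains $U_{xy},U_{xy'},U_{x'y},U_{x'y'}$. From $s\le U_{xy}+U_{xy'}$ and $s\le U_{x'y}+U_{x'y'}$ we obtain
$$q_{y,y'}:=sU_{xy}=sU_{xy}U_{x'y'}=sU_{x'y'}.$$
The projections $q_{y,y'}$, indexed by ordered adjacent pairs, form a partition of unity. They satisfy $U_{xy}=\sum_{y'}q_{y,y'}$ and $U_{x'y'}=\sum_yq_{y,y'}$.

So the rows of $x$ and $x'$ commute, and $U_{xy}U_{x'y'}=0$ unless $y\sim y'$. Together with the symmetric statement, this gives (Q2) and (Q3).

### Step 3. Walls

Let $C$ be a wall at $x$ and $D$ a wall at $y$. Write
$$U_{x'D}=\sum_{y'\in D}U_{x'y'},\qquad U_{Cy'}=\sum_{x'\in C}U_{x'y'}.$$
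Let $x',x''\in C$ be adjacent. If $U_{x'D}U_{x''y''}U_{xy}\ne0$, then $y''\notin\mathrm{st}\,y$ and $y''$ is adjacent to a vertex of $D$. So $y''\in D$, and
$$U_{x'D}U_{xy}=U_{x'D}U_{x''D}U_{xy}.$$
The right side is symmetric in $x',x''$ by Step 2. Since $C$ is connected,
$$R_{CD}:=U_{x'D}U_{xy}$$
is independent of $x'\in C$. Similarly, $R'_{CD}:=U_{Cy'}U_{xy}$ is independent of $y'\in D$.

For $x'\in C$ and $y'\in D$ we have $U_{x'y'}R'_{CD}=U_{x'y'}U_{xy}$. Summing over $y'$ gives $U_{x'D}R'_{CD}=R_{CD}$. Symmetrically, $U_{Cy'}R_{CD}=R'_{CD}$. For every vector $\xi$, each of $R_{CD}\xi$ and $R'_{CD}\xi$ is thus an orthogonal projection of the other. Hence $R_{CD}=R'_{CD}$.

We show that $R_{CD}$ is a projection. Let $y_1\ne y$. If $y_1\notin D$, take $y'\in D$ from Lemma 3.3. The common-neighbour part of (Q4) gives
$$U_{xy_1}R_{CD}=\sum_{x'\in C}U_{xy_1}U_{x'y'}U_{xy}=0.$$
At most one wall at $y$ contains $y_1$. Since $\sum_{D\text{ at }y}R_{CD}=U_{xy}$, the product vanishes for that wall too. Summing over $y_1\neq y$ yields
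$$U_{x'D}U_{xy}=U_{xy}U_{x'D}U_{xy}.$$
The right side is self-adjoint. So $U_{x'D}$ and $U_{xy}$ commute, and $R_{CD}$ is a projection. We have
$$\sum_{D\text{ at }y}R_{CD}=U_{xy}=\sum_{C\text{ at }x}R_{CD},\qquad\sigma_g\alpha_k(R_{CD})=R_{gC,kD}.\tag{7}$$

We need one consequence.

**(S)** *If $x',x''$ share a chamber and $y',y''$ lie in different walls $D',D''$ at some $c\in Y$, then $U_{x'y'}U_{x''y''}=0$.*

Indeed, insert $1=\sum_xU_{xc}$ between the factors. A nonzero term requires $x',x''\notin\mathrm{st}\,x$, so that they lie in the same wall $C$ at $x$. That term equals $U_{x'y'}R_{CD'}R_{CD''}U_{x''y''}=0$.

### Step 4. The common fundamental domain

For $v\in V$ put $R_v(D)=R_{[1,v],D}$. As $D$ ranges over all walls of $Y$, these projections form a partition of unity $R_v$.

If $v'\sim v$, then $R_v$ commutes with the row of $U$ indexed by $v'$. Indeed, choose $v''\in\mathrm{lk}\,v'\setminus\{v\}$. For $D$ at $y$ we have $R_v(D)=U_{v''D}U_{vy}$, and both $v''$ and $v$ are adjacent to $v'$.

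In the same way, $R_{v'}$ is built from the rows of $v'$ and of another neighbour of $v$. Both rows commute with $R_v$. So $R_v$ and $R_{v'}$ commute. By (Q2) and (W), the projections
$$p_h^{vv'}=\sum_{(w,w'):\,w\sim w'}R_v([h,w])R_{v'}([h,w']),\qquad h\in\Lambda,$$
form a partition of unity. Also $p_h^{vv'}=p_h^{v'v}$.

We claim that this partition does not depend on the edge. Let $v',v''$ be distinct neighbours of $v$, and suppose $p^{vv'}_{h'}p^{vv''}_{h''}\ne0$. Expanding, and using that $R_v$ commutes with $R_{v'}$ and $R_{v''}$, we find $w$ and $w',w''\in\mathrm{lk}\,w$ with
$$[h',w]=[h'',w],\qquad R_{v'}([h',w'])R_{v''}([h'',w''])\ne0.$$
Put $y'=h'w'$ and $y''=h''w''$. Then $U_{v'y'}U_{v''y''}\ne0$. Since $v''\in[1,v']$, we have
$$R_{v'}([h',w'])\le U_{v'',[h',w']},\qquad R_{v''}([h'',w''])\le U_{v''y''}.$$
Hence $y''\in[h',w']$. Symmetrically, $y'\in[h'',w'']$. Lemma 3.4 and (S) now force $h'=h''$. So the two partitions coincide, and the claim follows because $\mathcal G$ is connected.

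Write $p_h$ for the common value. By (7), $\alpha_k(p_h)=p_{kh}$. So $p=p_1$ is a $\Lambda$-fundamental domain.

Put $r_{vw}=R_{[1,v],[1,w]}\le U_{vw}$. The formula for $p$ shows that it commutes with $U_{vw}$ for $v\in V$ and $w\in W$, and that
$$u_{vw}:=pU_{vw}=\sum_{w'\sim w}r_{vw}r_{v'w'}\qquad\text{for every }v'\sim v.\tag{8}$$
The symmetric construction gives a $\Gamma$-fundamental domain $p'$ and projections
$$u'_{vw}:=p'U_{vw}=\sum_{v'\sim v}r_{vw}r_{v'w'}\qquad\text{for every }w'\sim w.$$
They satisfy $\sum_wu_{vw}=p$ and $\sum_vu'_{vw}=p'$.

Summing the two formulas over $v'$ and $w'$ respectively gives $\deg(v)u_{vw}=\deg(w)u'_{vw}$. Both $u_{vw}$ and $u'_{vw}$ are projections, so they are equal. Then $|V|p=|W|p'$, so $p=p'$.

Thus $p$ is a common fundamental domain, and $u$ satisfies (Q1) in the tracial algebra $pMp$. It inherits (Q2) and (Q3) from $U$.

### Step 5. The vertex groups

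Suppose $u_{vw}\ne0$ and fix $v'\sim v$. By (7), the projection $q=\sum_{w'\sim w}r_{v'w'}$ is invariant under $\Gamma_v\times\Lambda_w$. The groups $\Gamma_v$ and $\Lambda_w$ act simply transitively on the walls at $v$ and $w$. So (7) and (8) give
$$\sum_{g\in\Gamma_v}\sigma_g(u_{vw})=U_{vw}q=\sum_{k\in\Lambda_w}\alpha_k(u_{vw}).$$
Both sums are orthogonal because $u_{vw}\le p$. Their common value $f$ is a $\Gamma_v\times\Lambda_w$-invariant projection. Hence $fMf$ is a coupling of $\Gamma_v$ and $\Lambda_w$ with common fundamental domain $u_{vw}$. ∎

## 6. Applications

### Virtual isomorphism

We prove the first assertion of Theorem C. Put $\Gamma=A_{\mathcal G}$ and $\Lambda=A_{\mathcal H}$. These groups are icc, since no vertex is adjacent to all the others.

A Bichon isomorphism over $M_n(\mathbb C)$ gives, by Section 2 with $Q_{vw}=\mathbb C$, a map $\phi:L\Lambda\to L\Gamma\otimes M_n(\mathbb C)$ satisfying (1). Then $L^2(L\Gamma\otimes M_n(\mathbb C))$ is an $L\Lambda$–$L\Gamma$-bimodule generated by $n^2$ vectors on each side.

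Conversely, let $\mathcal X$ be a nonzero bimodule of finite dimension on both sides. Let $\mathcal R$ be the hyperfinite II$_1$ factor, and let the two groups act by conjugation on $M=B(\mathcal X)\bar\otimes\mathcal R$.

Modules over a II$_1$ factor are classified by dimension. So, as an $L\Gamma\bar\otimes\mathcal R^{\rm op}$-module,
$$\mathcal X\otimes L^2\mathcal R\cong\ell^2\Gamma\otimes\mathcal Y$$
for an $\mathcal R^{\rm op}$-module $\mathcal Y$ of finite dimension. The projection onto $\delta_1\otimes\mathcal Y$ is a finite-trace $\Gamma$-fundamental domain in $M$. The same argument applies to $\Lambda$, so $M$ is a coupling.

The projections $p,u_{vw}$ of Theorem B commute with $1\otimes\mathcal R$, so they lie in $B(\mathcal X)\otimes1$. Since $p$ has finite trace, it has finite rank. Thus $u$ is a Bichon isomorphism over a matrix algebra. ∎

### Atomic graphs from linear systems

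Consider a finite system $\sum_{i\in I_l}\xi_i=b_l$ over $\mathbb Z/2$, with each $I_l$ nonempty. An *operator solution* in $Q$ is a family of self-adjoint unitaries $X_i\in Q$ such that, for each $l$, the $X_i$ with $i\in I_l$ commute and have product $(-1)^{b_l}$. The next construction adapts those of [CFI, AMR].

**Proposition 6.1.** *From such a system one can compute atomic graphs $\mathcal G_0,\mathcal G_b$ that are Bichon isomorphic over $Q$ if and only if the system has an operator solution in $Q$.*

*Proof.* Build a graph $\mathcal K_b$ as follows. For each variable $i$, take a *fibre* of two vertices $(i,0),(i,1)$. For each equation $l$, take a fibre of vertices $(l,f)$, where $f:I_l\to\mathbb Z/2$ has sum $b_l$. Join $(l,f)$ to $(i,f(i))$ for $i\in I_l$. Build $\mathcal K_0$ in the same way from the homogeneous system.

Number the fibres $F_1,\dots,F_m$ in the same way in both graphs. Let $d\ge3$ exceed all degrees so far. Add to each graph a clique $c_1,\dots,c_{(m+1)d+1}$, and join every vertex of $F_j$ to $c_1,\dots,c_{jd}$. Now $F_j$ is exactly the set of vertices with degree in $[jd,(j+1)d)$. Let $\mathcal G_0,\mathcal G_b$ be obtained by adding a midpoint to every edge.

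These graphs are connected, with girth at least $6$ and minimal degree $2$. The complement of a star is the subdivision of $\mathcal K_0$ or $\mathcal K_b$ with one or two vertices deleted, possibly with pendant midpoints attached. It is connected, because one of the universal vertices $c_1,c_2,c_3$ survives. So the graphs are atomic.

Given an operator solution, put $P_i^a=(1+(-1)^aX_i)/2$ and
$$u_{(i,a),(i,a')}=P_i^{a+a'},\qquad u_{(l,f),(l,f')}=\prod_{i\in I_l}P_i^{f(i)+f'(i)},\qquad u_{c_j,c_j}=1,$$
with all other entries zero. The product $\prod_iP_i^{g(i)}$ vanishes unless $\sum_i g(i)=b_l$, which gives (Q1). For $i\in I_l$, the first two displayed entries commute, and their product vanishes unless $f(i)+a=f'(i)+a'$. This gives (Q2) and (Q3) from $\mathcal K_0$ to $\mathcal K_b$.

Extend $u$ to midpoints by
$$u_{\{v,v'\},\{w,w'\}}=u_{vw}u_{v'w'}+u_{vw'}u_{v'w},$$
with zero entries between midpoints and old vertices. By (Q1)–(Q3) for the old entries, these are projections with row and column sums $1$. The displayed projection commutes with rows $v,v'$. It annihilates the entries of these rows outside columns $w,w'$, and the entries of these columns outside rows $v,v'$. So we have a Bichon isomorphism from $\mathcal G_0$ to $\mathcal G_b$.

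Conversely, let $u$ be such an isomorphism. By (Q1) and (Q2),
$$\deg(v)u_{vw}=u_{vw}\sum_{v'\sim v,\ w'\sim w}u_{v'w'}=\deg(w)u_{vw}.$$
So $u$ preserves fibres. Hence $X_i=u_{(i,0),(i,0)}-u_{(i,0),(i,1)}$ is a self-adjoint unitary. For each $l$, the projections $P_f=u_{(l,0),(l,f)}$ sum to $1$.

For $i\in I_l$, the vertices $(l,f)$ and $(i,a)$ have a common neighbour exactly when $a=f(i)$. By (Q4),
$$X_i=\sum_f(-1)^{f(i)}P_f\qquad(i\in I_l).$$
These operators commute and have product $(-1)^{b_l}$. ∎

### Proof of Theorem C, items 1–3

The *solution group* $G$ of a system has generators $x_i$ and a central generator $J$, all of square $1$. Its other relations say that the $x_i$ with $i\in I_l$ commute and have product $J^{b_l}$.

A tracial operator solution exists if and only if $J\neq1$. Indeed, a solution gives a representation with $J\mapsto-1$. Conversely, if $J\ne1$, take $Q=\frac{1-J}2LG$.

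Slofstra [Sl] proved that it is undecidable whether $J\ne1$. He also constructed a system with $J\ne1$ and no finite-dimensional operator solution. The Mermin–Peres magic square [Me] is a system with a solution in $M_4(\mathbb C)$ and none in $\mathbb C$.

By Proposition 6.1 and Theorem B, the groups $A_{\mathcal G_0}$ and $A_{\mathcal G_b}$ are vNE, equivalently vNOE, exactly when $J\ne1$. This proves item 3.

The magic square gives item 1 and Slofstra's system gives item 2, using the criterion for virtual isomorphism. In both cases the graphs are not isomorphic, since there is no solution in $\mathbb C$. So the groups are not measure equivalent [HH], and their factors are not isomorphic [HI]. ∎

### Proof of Corollary D

All fundamental domains of one action have the same trace, so the first claim follows from Theorem B.

The groups $\Gamma$ and $\Gamma\times\mathbb Z/2$ are commensurable, hence vNE. A coupling between them with a common fundamental domain would restrict to a self-coupling of $\Gamma$ whose fundamental domains have trace ratio $2$. So they are not vNOE.

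Finally, take the graph products over the pentagon with all vertex groups $\Gamma$, and with all vertex groups $\Gamma\times\mathbb Z/2$. By Theorem B they are not vNE. ∎
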